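# NONCOMMUTATIVE BLOCH THEORY IN HIGHER RANK: THE BETHE–SOMMERFELD CONJECTURE ON PRODUCTS OF HYPERBOLIC SPACES

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the generalized Bethe–Sommerfeld conjecture of Marcolli and Mathai on all products of rank one symmetric spaces, for every cocompact lattice, irreducible or not, and every bounded measurable periodic potential. In any invariant magnetic field, the spectrum at high energy is a half-line, it is purely absolutely continuous, and the density of states is real analytic.

## Introduction

This paper determines the high energy spectrum of periodic Schrödinger operators on a class of symmetric spaces of arbitrary rank.

Let $X=Y_1\times\dots\times Y_r$, where each $Y_j$ is a real, complex, quaternionic or octonionic hyperbolic space, and let $n=\dim X$. Let $\Gamma$ be a cocompact lattice, possibly with torsion, in the identity component $G$ of the isometry group. We consider
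$$H=(d+i\eta)^*(d+i\eta)+V,$$
where $\omega=d\eta$ is a $G$-invariant 2-form, possibly zero, and $V$ is real, bounded, measurable and $\Gamma$-invariant. This operator commutes with a projective action of $\Gamma$.

On Euclidean space of dimension at least two, the Bethe–Sommerfeld conjecture says that a periodic Schrödinger operator has finitely many spectral gaps. After work in low dimensions, including [DT] and [Sk], Parnovski [P] proved it for smooth potentials in all dimensions. These proofs rest on Floquet theory, which is unavailable for our groups.

Sunada [Su] and Brüning and Sunada [BS] used group $C^*$-algebras instead. They showed that gaps can accumulate only at infinity if the Kadison constant is positive. Marcolli and Mathai [MM], extending [CHMM], established this positivity for rational fluxes on hyperbolic 2-orbifolds and on real and complex hyperbolic spin 4-manifolds. They proposed the *generalized Bethe–Sommerfeld conjecture*: a periodic operator $\Delta+V$ has finitely many gaps altogether. The $K$-theoretic method gives no control over gaps escaping to infinity.

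We prove in Theorem 3.2 that for every $\varepsilon>0$ there is a threshold
$$E_0=C(X,\Gamma,\omega,\varepsilon)\,(1+\|V\|_\infty)^{2+\varepsilon}$$
above which *$H$ has no gaps and has purely absolutely continuous spectrum*. The integrated density of states $N$ is real analytic there, and Weyl's law can be differentiated:
$$N'(E)=\tfrac n2\,c_nE^{n/2-1}\big(1+O(E^{-1/2+\varepsilon})\big),\qquad c_n=\frac{(4\pi)^{-n/2}}{\Gamma(n/2+1)} .$$
The conjecture for these spaces follows in Corollary 3.3. They include every symmetric space of noncompact type of dimension at most four.

Our main concern is the case $r\ge2$, for which we know of no earlier result of this kind. There $X$ contains flats and $\Gamma$ is not a hyperbolic group. For an irreducible lattice, such as a quaternionic Hilbert modular group, no nonconstant periodic potential separates variables.

Absolute continuity is known for periodic operators on trees [ABS] and for a random model on a hyperbolic lattice [BO]. Analyticity of the density of states is known for certain random models on trees [AK]. See [HLMSU] for the lack of a comparable theory on the hyperbolic plane.

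The proof shows that the powers of a wave propagator decay locally at an exponential rate. As in [An], we expand a long propagator into words. Most letters are free waves, and the rest are treated as arbitrary defects. Each word travels far in some factor $Y_j$, so a path that returns must backtrack many times in that factor. We show that backtracking along two free waves gains an arbitrary power of the frequency, *whatever periodic operator stands between them*. This uses the strong spectral gap of $\Gamma\backslash G$; mixing was used to bound Hilbert–Schmidt norms of propagated operators in [LS]. The gain is in a Hilbert–Schmidt norm, and Chatterji's rapid decay theorem [Ch] converts it to an operator norm. A bisection argument then multiplies a number of gains proportional to the length of the word.

Section 1 collects the tools, Section 2 proves the decay estimate, and Section 3 derives the spectral consequences.

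## 1. Preliminaries

### 1.1. Projectively periodic operators

Rescale $X$ so that every $Y_j$ has curvature at most $-1$. Write $G=\prod G_j$ and choose $\eta=\sum\eta_j$ with $\eta_j$ a form on $Y_j$. Put $\Delta_j=(d+i\eta_j)^*(d+i\eta_j)$ and $\Delta=\sum\Delta_j$, so that $H=\Delta+V$. Passing to a subgroup of finite index, we may assume that $\Gamma$ is torsion free and is a product of irreducible lattices. Adding a constant, we may assume $V\ge0$.

Let $\widehat G_j$ be the group of unitary automorphisms of the trivial line bundle over $Y_j$ which preserve $d+i\eta_j$ and cover an element of $G_j$. It is a central extension of $G_j$ by the circle. An operator on $L^2(X)$ is *periodic* if it commutes with the preimage of $\Gamma$ in $\widehat G=\prod\widehat G_j$.

Let $\mathcal F$ be a bounded fundamental domain. The bounded periodic operators form a von Neumann algebra with the faithful normal trace $\operatorname{tr}A=\operatorname{Tr}(1_{\mathcal F}A1_{\mathcal F})$; see [MM, §1.2]. We identify operators with their kernels and put
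$$\|A\|_2^2=\operatorname{tr}(A^*A)=\int_{\mathcal F\times X}|A(x,x')|^2 .$$
Then $\|BAB'\|_2\le\|B\|\,\|A\|_2\,\|B'\|$. Throughout, $|A|$ denotes the $\Gamma$-invariant operator with kernel $|A(x,x')|$. We say that $A$ has *propagation* at most $R$ if its kernel vanishes for $d(x,x')>R$. The integrated density of states is
$$N(E)=\operatorname{vol}(\mathcal F)^{-1}\operatorname{tr}1_{(-\infty,E]}(H).$$

Fix a base point $o$ and a unit vector $\mathbf e$ in the fibre over it. A kernel can be regarded as the function $A(g,g')=\langle A(go,g'o)g'\mathbf e,g\mathbf e\rangle$ on $\widehat G\times\widehat G$.

### 1.2. Invariant kernels on one factor

Fix $Y=Y_j$, and write $S=G_j$, $\widehat S=\widehat G_j$ and $\Delta_Y=\Delta_j$. Put $|g|=d(o,go)$, and let $a_t\in\widehat S$ be the unit speed transvections along a geodesic through $o$. The area $J(t)$ of the sphere of radius $t$ is asymptotic to a constant times $e^{2\rho t}$, with $\rho>0$.

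An $\widehat S$-invariant kernel has the form $K(g,g')=K(g^{-1}g')$. It is determined by $K(t):=K(a_t)$, since $K(ka_tk')=\chi(kk')K(t)$, where $\chi$ is the character by which the stabilizer of $o$ acts on $\mathbf e$. For such kernels we put $\|K\|_2^2=\int_0^\infty|K|^2J\,dt$.

We use the following facts on the spherical transform. See [Ko], and [FJ], [Sh] for the magnetic case, which occurs only on complex hyperbolic spaces, the hyperbolic plane included.

Every square integrable invariant kernel is a function of $\Delta_Y$. There are constants $e_Y$ and $c_Y$ such that the Plancherel measure consists of finitely many atoms and of the density $c_Y|\mathbf c(\mu)|^{-2}d\mu$ at $\Delta_Y=\mu^2+e_Y$, $\mu>0$. For $m\in C_c(0,\infty)$, the operator equal to $m(\sqrt{\Delta_Y-e_Y})$ on the continuous spectrum, and to zero elsewhere, has kernel
$$K_m(t)=c_Y\int_0^\infty m(\mu)\,\varphi_\mu(t)\,|\mathbf c(\mu)|^{-2}d\mu .\tag{1.1}$$
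The spherical functions $\varphi_\mu$ and the function $\mathbf c$ have these properties.

* **(S1)** As a function of $\mu$, $\varphi_\mu(t)$ is the Fourier transform of a measure on $[-t,t]$ of total variation at most $\Xi(t)\le C(1+t)e^{-\rho t}$. Here $\Xi$ is Harish-Chandra's function.
* **(S2)** Uniformly for $t,\mu\ge1$,
$$\varphi_\mu(t)=e^{-\rho t}\big(\mathbf c(\mu)e^{i\mu t}+\mathbf c(-\mu)e^{-i\mu t}+O(e^{-ct})\big).$$
* **(S3)** One has $\mathbf c(-\mu)=\overline{\mathbf c(\mu)}$. On $[1,\infty)$ the functions $\mathbf c^{\pm1}$ and all their derivatives are $O(\mu^{\dim Y})$, and $|\mathbf c(\mu)|^{-2}$ is a constant times $\mu^{\dim Y-1}(1+O(\mu^{-2}))$.

Convolving the Plancherel measures of the factors, we find that the integrated density of states of $\Delta$ is $N_0(E)=c_nE^{n/2}+O(E^{n/2-1})$. The variational principle gives
$$N_0(E-\|V\|_\infty)\le N(E)\le N_0(E).\tag{1.2}$$

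### 1.3. Rapid decay and the spectral gap

**Lemma 1.1.** *There are $C,q$ such that every periodic kernel of propagation at most $R$ satisfies*
$$\|A\|\le\big\||A|\big\|\le C(1+R)^q\|A\|_2 .$$
*The same holds for invariant kernels on $Y$.*

**Proof.** By [Ch, Theorem 0.1], cocompact lattices in products of rank one groups have property (RD). That is, convolution on $\ell^2(\Gamma)$ by a function supported in a ball of radius $R$ has norm at most $C(1+R)^q$ times the $\ell^2$ norm of the function. The norm of $|A|$ is at most that of convolution by $\gamma\mapsto\|1_{\mathcal F}A1_{\gamma\mathcal F}\|_{HS}$, which proves the first assertion. For invariant kernels, Schur's test with $\Xi$ gives $\||K|\|\le\int|K|\,\Xi\, J\,dt$, and we apply Cauchy–Schwarz. ⋄

Let $\pi$ be the representation of $S$ on a multiple $\mathcal K$ of $L^2(\Gamma\backslash G)$. Write $\mathcal K=\mathcal K^S\oplus\mathcal K_0$, where $\mathcal K^S$ is the space of invariant vectors. For a function $Z$ on $S$ or $\widehat S$, let $|\nabla Z|$ be the sum of the lengths of its left and right gradients.

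**Lemma 1.2.** *There are $C,c>0$ such that every $Z\in C^1_c(S)$ supported in $|g|\ge R$ satisfies*
$$\|\pi(Z)|_{\mathcal K_0}\|\le Ce^{-cR}\int_S(|Z|+|\nabla Z|).$$

**Proof.** An irreducible lattice in a connected semisimple group with finite centre and no compact factors has a strong spectral gap. This means that, for one finite $p$, every nontrivial irreducible constituent of $L^2$ of the quotient has a dense set of vectors with $L^p$ matrix coefficients. The theorem rests on work of Margulis, Burger–Sarnak and Clozel; see the introduction of [KS]. Apply it to the irreducible factor of $\Gamma$ whose ambient group contains $S$. By [CHH], matrix coefficients of smooth vectors of $\mathcal K_0$ are then bounded by $Ce^{-c|g|}$ times Sobolev norms of a fixed order.

Let $\beta$ be a standard mollifier on $S$ at scale $\epsilon$. On $\mathcal K_0$ we get $\|\pi(\beta)\pi(g)\pi(\beta)\|\le C\epsilon^{-C}e^{-c|g|}$. Also $\|Z-\beta*Z*\beta\|_1\le C\epsilon\|\nabla Z\|_1$. Take $\epsilon=e^{-c'R}$ with $c'$ small. ⋄

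### 1.4. Two consequences of negative curvature

**Lemma 1.3.** *(a) If an invariant kernel $K$ is $C^1$ and vanishes for $t\le1$, then $|\nabla K|(g)\le C(|K|+|K'|)(|g|)$.*

*(b) If $|gg'|\ge|g|+|g'|-R$, then for $Z\in C^1(\widehat S)$ and $\xi$ in the Lie algebra,*
$$\Big|\tfrac{d}{ds}\big|_{s=0}Z(ge^{s\xi}g')\Big|\le C_R\,|\xi|\,|\nabla Z|(gg').$$

**Proof.** (a) Let $\mathfrak k$ and $\mathfrak a$ be the Lie algebras of the stabilizer of $o$ and of $\{a_t\}$. The Lie algebra of $\widehat S$ equals $\operatorname{Ad}(a_{\pm t})\mathfrak k+\mathfrak a+\mathfrak k$, with components bounded uniformly for $t\ge1$.

(b) Write $gg'=ka_uk'$. The point $go$ is within a bounded distance of the segment $[o,gg'o]$. Hence $g=ka_tb$ and $g'=b^{-1}a_{u-t}k'$, with $0\le t\le u$ and $b$ in a compact set depending on $R$. Split $\operatorname{Ad}(b)\xi=\xi_-+\xi_+$ according to the negative and nonnegative weights of $\mathfrak a$. Move $\xi_-$ to the far left and $\xi_+$ to the far right. The resulting vectors $\operatorname{Ad}(ka_t)\xi_-$ and $\operatorname{Ad}(a_{u-t}k')^{-1}\xi_+$ are $O(|\xi|)$. ⋄

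Let $(y|z)_x=\frac12(d(x,y)+d(x,z)-d(y,z))$. Nica and Špakula [NS, Theorem 5.1] proved that any four points of a CAT$(-1)$ space satisfy
$$e^{-(y|z)_x}\le e^{-(y|z')_x}+e^{-(z'|z)_x}.\tag{1.3}$$

For a large number $L$, write $|y-z|=d_Y(y,z)/L$. Fix a smooth $\Phi:\mathbb R\to[0,1]$ equal to $0$ on $(-\infty,-1]$ and to $1$ on $[1,\infty)$. The *bisector function* of a pair $(y',y'')$ is
$$f(y)=\Phi(|y-y''|-|y-y'|).$$
It varies appreciably only near the midpoint of the pair.

**Lemma 1.4.** *Let $L$ be large, $|y-z|\le1$ and $i\ge1$. If one of the four distances $|\cdot-\cdot|$ from $\{y,z\}$ to $\{y',y''\}$ exceeds $\frac12|y'-y''|+3+i$, then $|f(y)-f(z)|\le e^{-iL}$.*

**Proof.** By symmetry, let the large distance be $|y-y'|$. If $f(y)\ne f(z)$, both arguments of $\Phi$ lie in $[-3,3]$. So $(y|y'')_{y'}$ and $(z|y'')_{y'}$ are at most $\frac L2(|y'-y''|+3)$. Also $(y|z)_{y'}\ge L(|y-y'|-1)$. By (1.3) and the mean value theorem,
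$$\big|(y|y'')_{y'}-(z|y'')_{y'}\big|\le e^{-(i+1/2)L}.$$
The two arguments of $\Phi$ differ by $2/L$ times the left side. ⋄

## 2. Local decay of the propagator

Fix $0<\delta<1/10$. Let $\lambda$ be a large frequency, put $L=\lambda^\delta$, and assume
$$0\le V\le\lambda^{1-3\delta}.\tag{2.1}$$
A quantity is *negligible* if it is $O(\lambda^{-M})$ for every $M$. All constants in this section are independent of $\lambda$ and $V$.

Once a factor $Y$ is chosen, $y,y'$ denote the projections of $x,x'$ to $Y$, and we put
$$(\Pi_DA)(x,x')=1_{|y-y'|\le D}\,A(x,x'),\qquad A^\vartheta(x,x')=e^{i\vartheta d_Y(y,y')}A(x,x').$$

### 2.1. Wave packets

Let $L/2\le l\le CL$. A *packet of length $l$* is an invariant kernel $K$ on $Y$, of propagation $O(L)$, such that $\|K-K_m\|_2$ is negligible for some
$$m(\mu)=e^{-il\mu}b(\mu),\qquad b\in C_c^\infty(1,\lambda^2),\qquad \sup|b^{(i)}|\le C_i\lambda^C\quad(i\ge0).$$
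The exponent $C$ is independent of $i$. By Lemma 1.1, packets have operator norm at most a power of $\lambda$.

**Lemma 2.1.** *Let $K$ be a packet of length $l$.*

*(a) Up to an error negligible in $\|\cdot\|_2$ and in operator norm, $K(t)=e^{-\rho t}u(t)$, where $u$ is smooth, is supported in $|t-l|\le L/10$, and satisfies $|u|+|u'|\le\lambda^C$.*

*(b) The product of packets of lengths $l_1$ and $l_2$ is a packet of length $l_1+l_2$.*

*(c) If $b$ is supported in $(2,\lambda^2-1)$, then $K^\vartheta$ is a packet of length $l$, uniformly for $|\vartheta|\le1$.*

**Proof.** Put
$$u_m(t)=c_Y\int e^{i\mu(t-l)}\,b(\mu)\,\mathbf c(-\mu)^{-1}d\mu .$$
Integration by parts gives $|u_m(t)|\le C_i\lambda^C|t-l|^{-i}$ for every $i$.

For $t\le l/2$, insert (S1) in (1.1) and integrate by parts in $\mu$. This shows that $e^{\rho t}K_m(t)$ is negligible. For $t\ge l/2$, insert (S2). The term with phase $e^{-i\mu(t+l)}$ is $O(\lambda^C(t+l)^{-i})$ for every $i$, and the remainder is $O(\lambda^Ce^{-ct})$. Thus $K_m$ agrees with $e^{-\rho t}u_m$, smoothly cut off to $|t-l|\le L/10$, up to a negligible error in $\|\cdot\|_2$. Together with Lemma 1.1 this proves (a).

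For (b), multiply the two functions $m$. For (c), observe that $e^{i\vartheta t}u_m=u_{m'}$, where $m'(\mu)=m(\mu-\vartheta)\mathbf c(-\mu)/\mathbf c(\vartheta-\mu)$ is again of the required form. ⋄

### 2.2. The gain from backtracking

We let packets act on $L^2(X)$ in the variable $y$. In the next proposition there is no restriction on the propagation of $A$ in the other factors.

**Proposition 2.2.** *Let $K_1,K_2$ be packets of lengths $l_1,l_2$, and suppose $(D+D'+\frac34)L\le l_1+l_2$. Then for every $M$ and every periodic kernel $A$ with $A=\Pi_{D'}A$,*
$$\|\Pi_D(K_1AK_2)\|_2\le C_M\lambda^{-M}\|A\|_2 .$$

**Proof.** We may assume that $K_1,K_2$ have exactly the form in Lemma 2.1(a).

Let $\widehat G'$ be the product of the other groups $\widehat G_i$, and put $\mathcal K=L^2(\Gamma\backslash G\times\widehat G')$. For $s,s'\in\widehat S$, let $\mathbf A(s,s')\in\mathcal K$ be the function $(g,g')\mapsto A(gs,gs'g')$. Normalize Haar measures so that stabilizers have mass one. Then
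$$\mathbf A(s_0s,s_0s')=\pi(s_0)\mathbf A(s,s'),\qquad \|A\|_2^2=\int_0^\infty\|\mathbf A(1,a_t)\|^2J(t)\,dt .$$
So $\mathbf A$ is an equivariant $\mathcal K$-valued kernel on $Y$. Multiplication by $K_1$ and $K_2$, and the cutoffs $\Pi_D$, respect the decomposition $\mathcal K^S\oplus\mathcal K_0$. We treat the two summands separately.

*Values in $\mathcal K^S$.* In an orthonormal basis, the components $A_i$ of $\mathbf A$ are invariant kernels. They commute with $K_1$, so
$$\Pi_D(K_1A_iK_2)=\Pi_D\big(A_i\,\Pi_{D+D'}(K_1K_2)\big).$$
By Lemmas 2.1 and 1.1, $\Pi_{D+D'}(K_1K_2)$ has negligible operator norm. This settles the first summand.

*Values in $\mathcal K_0$.* Pair with an equivariant $\mathcal K_0$-valued kernel $\mathbf A'=\Pi_D\mathbf A'$. In polar coordinates,
$$\langle K_1\mathbf AK_2,\mathbf A'\rangle=\int_0^{DL}\!\!\int_0^{D'L}\big\langle\pi(Z_{u,v})\mathbf A(1,a_v),\mathbf A'(1,a_u)\big\rangle J(v)J(u)\,dv\,du,\tag{2.2}$$
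where $Z_{u,v}(s)=K_1(s)K_2(a_{-v}s^{-1}a_u)$. This function descends to $S$. Define $Z^+_{u,v}$ by the same formula, with both kernels replaced by the positive function $K^+(g)=e^{-\rho|g|}1_{|g|\le CL}$. We claim that
$$\|\pi(Z_{u,v})|_{\mathcal K_0}\|\le\lambda^Ce^{-cL}\|Z^+_{u,v}\|_{L^1(S)} .\tag{2.3}$$

For $s$ in the support of $Z_{u,v}$, consider the points $y_0=o$, $y_1=so$, $y_2=sa_vo$ and $y_3=a_uo$. They satisfy
$$d(y_0,y_1)+d(y_2,y_3)\ge d(y_0,y_3)+d(y_1,y_2)+L/2 .$$
Put $P=(y_1|y_3)_{y_0}$ and $Q=(y_0|y_2)_{y_1}$. By hyperbolicity, the configuration is a tree up to bounded errors. In this tree the segments $[y_0,y_3]$ and $[y_1,y_2]$ are joined by a bridge from $a_Po$ to $sa_Qo$, of length at least $L/4-O(1)$.

Choose $\theta\in C_c^\infty(-1,1)$ whose integer translates sum to $1$. Write $Z_{u,v}$ as the sum of the $O(L^2)$ nonzero functions $Z_{u,v}\,\theta(P-i)\,\theta(Q-i')$. In each of them substitute $s=a_iga_{-i'}$, which does not change the norm of the associated operator. On the support we now have $|g|\ge L/5$ and
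$$|g_1gg_2|\ge|g_1|+|g|+|g_2|-O(1)\quad\text{for } g_1\in\{a_i,a_{i-u}\},\ g_2\in\{a_{-i'},a_{v-i'}\}.$$
The kernels $K_1$ and $K_2$ are evaluated at one of these four products or at its inverse. The functions $P$ and $Q$ are affine in the four numbers $|g_1gg_2|$. By Lemma 1.3, our function of $g$ and its left and right gradients are therefore bounded by $\lambda^CZ^+_{u,v}(a_iga_{-i'})$. Lemma 1.2 now gives (2.3).

Let $a$ and $a'$ be the positive radial kernels $\|\mathbf A\|$ and $\|\mathbf A'\|$. By (2.3), and by (2.2) for the trivial representation,
$$|\langle K_1\mathbf AK_2,\mathbf A'\rangle|\le\lambda^Ce^{-cL}\langle K^+aK^+,a'\rangle\le\lambda^Ce^{-cL}\|K^+\|^2\,\|a\|_2\,\|a'\|_2 .$$
Lemma 1.1 gives $\|K^+\|\le L^C$, which completes the proof. ⋄

### 2.3. Letters and words

Let $\zeta$ be an even smooth probability density supported in $[-1,1]$, with $\zeta(0)=1/2\pi$. Put $\psi(\mu)=\int e^{is\mu}\zeta(s)\,ds$. Then
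$$\psi(0)=1,\qquad|\psi(\mu)|\le1-c\min(\mu^2,1),\qquad\sum_{\nu\in\mathbb Z}\psi(\mu-\nu)=1,\tag{2.4}$$
the last by Poisson summation. With $T=L-1$, define
$$h_+(\mu)=e^{-iT(\mu-\lambda)}\psi\Big(\frac{\mu-\lambda}L\Big),\qquad h(\mu)=h_+(\mu)+h_+(-\mu),\qquad U=h(\sqrt H).$$
The function $h$ is even and its Fourier transform is supported in $[-L,L]$. By finite propagation speed, $U$ has propagation at most $L$. By (1.2), $\|U\|_2\le\lambda^C$.

For $\nu\in\mathbb Z^r$ with $\lambda/2\le|\nu|\le2\lambda$, put
$$f_\nu(\mu_1,\dots,\mu_r)=e^{iT\lambda}\,\psi\Big(\frac{|\nu|-\lambda}L\Big)\prod_{j}e^{-iT\nu_j\mu_j/|\nu|}\,\psi(\mu_j-\nu_j).$$
When all $\nu_j\ge0$, let $F_\nu$ be the sum of $f_{\nu'}(\sqrt{\Delta_1},\dots,\sqrt{\Delta_r})$ over the distinct vectors $\nu'$ obtained from $\nu$ by changes of sign. It is a tensor product of even functions of the operators $\sqrt{\Delta_j}$. Its propagation in $Y_j$ is at most $L\,\ell_j(F_\nu)$, where
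$$\ell_j(F_\nu)=\big(T\nu_j/|\nu|+1\big)/L .$$
Finally put $F=\sum F_\nu$, $R=U-F$ and $\ell_j(R)=1$.

**Lemma 2.3.** *$\|R\|\to0$ as $\lambda\to\infty$, uniformly under (2.1).*

**Proof.** Let $g(x)$ be $h_+(\sqrt x)$ multiplied by a fixed smooth cutoff in $x/\lambda^2$, supported in $(\frac14,4)$ and equal to $1$ near $1$. It differs negligibly from $h(\sqrt x)$ on $[0,\infty)$, and $\|g^{(i)}\|_{L^2}\le C(L/\lambda)^i(L\lambda)^{1/2}$ for $i=1,2$. Since $\|e^{itH}-e^{it\Delta}\|\le|t|\,\|V\|_\infty$, Fourier inversion gives
$$\|g(H)-g(\Delta)\|\le C\|V\|_\infty\|g'\|_{L^2}^{1/2}\|g''\|_{L^2}^{1/2}\le C\|V\|_\infty L^2/\lambda\le C\lambda^{-\delta}.$$

Next multiply $h(|\mu|)$ by $1=\sum_{\nu\in\mathbb Z^r}\prod_j\psi(\mu_j-\nu_j)$. The terms with $|\nu|\notin[\lambda/2,2\lambda]$ have negligible sum. In the others, use
$$\big||\mu|-\nu\cdot\mu/|\nu|\big|\le C|\mu-\nu|^2/\lambda$$
in the phase and $\big||\mu|-|\nu|\big|\le|\mu-\nu|$ in the amplitude. Since $\psi$ decreases rapidly, this gives $\|h(\sqrt\Delta)-F\|\le C(L/\lambda+1/L)$. ⋄

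The operators $F_\nu$ and $R$ are the *letters*. A *word* is a finite sequence of letters, and the same symbol denotes their product. Every letter $B$ satisfies
$$0<\ell_j(B)\le1,\qquad\sum_j\ell_j(B)\ge1 .\tag{2.5}$$
Fix $\alpha=10^{-3}$ and $p=4r/\alpha$. Define weights by $w(R)=1$ and $w(F_\nu)=1/p$, and extend $\ell_j$ and $w$ additively to words. A word is *regular* if $w(W)<1$, that is, if it has fewer than $p$ letters and none of them is $R$.

Until the end of §2.4 we fix $Y=Y_j$ and write $\ell=\ell_j$.

**Corollary 2.4.** *The following hold uniformly over regular words $W_1,W_2$ with $\ell(W_i)\ge1$, and over $|\vartheta|\le1$.*

*(a) If $D+1\le\ell(W_1)$, then $\|\Pi_DW_1\|_2$ is negligible.*

*(b) If $D+1\le\ell(W_1)+\ell(W_2)$, then $\|\Pi_D(W_1W_2^\vartheta)\|_2$ is negligible.*

*(c) If $D+D'+1\le\ell(W_1)+\ell(W_2)$ and $A=\Pi_{D'}A$ is periodic, then $\|\Pi_D(W_1AW_2^\vartheta)\|_2$ is at most a negligible multiple of $\|A\|_2$.*

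**Proof.** A regular word is a tensor product $K\otimes K'$. Here $K$ is a function of $\sqrt{\Delta_Y}$, and $K'$ is an invariant operator on the other factors with $\|K'\|\le C$ and $\|K'\|_2\le\lambda^C$.

If $\ell(W)\ge1$, some letter has $\nu_j\ge\lambda/4p$. Up to a negligible error, we can then cut off the function defining $K$ to $|\mu-\nu_j|\le\lambda/8p$. On this interval all terms coming from a change of sign are negligible. What remains is $e^{-il\mu}$, with $l=L\ell(W)-O(1)$, times a function with bounded derivatives. The substitution $\mu\mapsto\sqrt{\mu^2+e_Y}$ preserves this form, because $l=O(\lambda)$. So $K$ is a packet of length $l$ to which Lemma 2.1(c) applies.

Now (a) and (b) follow from Lemma 2.1. For (c), apply Proposition 2.2 to $K_1'AK_2'$. ⋄

### 2.4. The estimate for arbitrary words

By Lemma 1.1, there is a fixed positive power $\kappa$ of $\lambda$ with two properties. First, every letter satisfies $\|B\|_2\le\kappa$ and $\||B|\|\le\kappa$. Second,
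$$\big\||A|\big\|\le\kappa(1+k)^q\|A\|_2\tag{2.6}$$
whenever $A$ is periodic with propagation at most $kL$ in each factor. Put $\Lambda(k)=\kappa^{3k}(1+k)^{-q-2}$. For large $\lambda$,
$$\kappa^i\Lambda(k-i)\le\tfrac1{10}\Lambda(k)\qquad(1\le i\le k).\tag{2.7}$$

Define the *excess* of a word over a distance $D$, and a gain function, by
$$\operatorname{ex}(W,D)=\ell(W)-2D+17,\qquad \Psi(x)=\begin{cases}\frac12+\alpha x,&x>0,\\0,&x\le0.\end{cases}$$
The function $\Psi$ is nondecreasing and subadditive. It satisfies $\Psi(x)\ge\alpha x$, and $\Psi(x-2i)\ge\Psi(x)-i$ for integers $i\ge0$. The term $\frac12$ will pay for cutting a word into two pieces of positive excess.

**Proposition 2.5.** *Fix $M>0$ and put $\tau=\lambda^{-M}$. If $\lambda$ is large enough, then every word $W$ with $k\ge1$ letters satisfies, for all $D\ge18$,*
$$\|\Pi_DW\|_2\le\Lambda(k)\,\tau^{\Psi(\operatorname{ex}(W,D))-w(W)} .\tag{2.8}$$

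**Proof.** We use induction on $k$. The lower bounds imposed on $\lambda$ will not depend on $k$. Assume (2.8) for all words with fewer than $k$ letters.

*Step 1: cutting a word.* Let $\widetilde W=B_1\cdots B_{m}$ with $m\le k$. Its kernel is an integral over paths $x_0,\dots,x_m$, absolutely convergent for almost all endpoints. Let $y_0,\dots,y_m$ be the projections of a path to $Y$. Write $\widetilde W[Z]$ for the kernel obtained by inserting a function $Z$ of the path in this integral.

Let $f$ be the bisector function of $(y_0,y_m)$. For $0\le u<m$ write $\widetilde W=W_u'B_{u+1}W_u''$. Let $D\ge28$ and $D_i=D/2+4+i$. We claim that for $0\le b<b'\le m$,
$$\big\|\Pi_D\widetilde W[f(y_b)-f(y_{b'})]\big\|_2\le\tfrac1{10}\Lambda(m)\,\tau^{\Theta-w(\widetilde W)},\tag{2.9}$$
where
$$\Theta=\min_{b\le u<b'}\Big(\Psi(\operatorname{ex}(W'_u,D_0))+\Psi(\operatorname{ex}(W''_u,D_0))\Big).$$

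To see this, write $f(y_b)-f(y_{b'})$ as the sum of the increments $f(y_u)-f(y_{u+1})$. Each increment depends only on $y_0,y_u,y_{u+1},y_m$, so the interior points of $W_u'$ and $W_u''$ can be integrated out first. Lemma 1.4 then gives the pointwise bound
$$\big|\Pi_D\widetilde W[f(y_u)-f(y_{u+1})]\big|\le\sum_{i\ge0}e^{-iL}\,|\Pi_{D_i}W'_u|\;|B_{u+1}|\;|\Pi_{D_i}W''_u| ,$$
where the products on the right are compositions of operators.

Estimate the piece with more letters in $\|\cdot\|_2$, and the other piece in operator norm using (2.6). The induction hypothesis applies to both, since $D_i\ge18$. An empty piece is the identity and is omitted; this is consistent, because its excess is negative and $\Lambda(0)=1$. If both pieces are empty, use $\|B_1\|_2\le\kappa$.

Replacing $D_0$ by $D_i$ costs at most $\tau^{-2i}$, and $\sum_ie^{-iL}\tau^{-2i}\le2$ for large $\lambda$. Finally,
$$\sum_{k_1+k_2=m-1}\kappa^2\big(1+\min(k_1,k_2)\big)^q\Lambda(k_1)\Lambda(k_2)\le C\kappa^{-1}\Lambda(m).$$
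This proves (2.9).

*Step 2: the case $18\le D\le28$.* Here we prove (2.8) with an extra factor $\frac12$. Put $x=\operatorname{ex}(W,D)$, so that $\ell(W)\ge x+19$.

If $\Psi(x)\le w(W)$, the trivial bound $\|W\|_2\le\kappa^k$ suffices. So assume $\Psi(x)>w(W)$. Then $x>0$, and hence $\ell(W)>2D-17\ge D+1$. If $W$ is regular, then $\Psi(x)$ is bounded in terms of $p$, and Corollary 2.4(a) gives the result.

We are left with $\Psi(x)>w(W)\ge1$, which forces $x>500$. Factor
$$W=W_0W_1W'W_2,\qquad 30\le\ell(W_0)<31,\qquad 60\le\ell(W_1),\,\ell(W_2)<61 .$$

Suppose first that one of $W_0,W_1,W_2$ is not regular. Then $w(W')\le w(W)-1$, and
$$|\Pi_DW|\le|W_0W_1|\;|\Pi_{181}W'|\;|W_2| .$$
Since $\operatorname{ex}(W',181)\ge x-479>0$, passing to $W'$ lowers $\Psi$ by less than $\frac12$. The drop in $w$ compensates for this, and the induction hypothesis and (2.7) give the result.

Suppose now that $W_0,W_1,W_2$ are all regular. Use the notation of Step 1 for $\widetilde W=W_1W'W_2$. Let $W_1$ end at $y_b$, let $W_2$ begin at $y_{b'}$, and let $y_*$ be the initial point of $W_0$. On the support of $\Pi_DW$ we have $|y_*-y_m|\le28$, and so $|y_0-y_m|\le60$. Insert the identity
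$$1=\big(1-f(y_b)\big)+\big(f(y_b)-f(y_{b'})\big)+f(y_{b'}).$$
We show that each of the three terms contributes at most $\frac1{10}$ of the right side of (2.8).

*The middle term.* Apply (2.9) with $60$ in place of $D$, so that $D_0=34$. For $b\le u<b'$, the piece $W_u'$ contains $W_1$ and the piece $W_u''$ contains $W_2$. Both excesses are therefore positive, and their sum is at least $\ell(W)-134\ge x-115$. Thus
$$\Theta\ge1+\alpha(x-115)\ge\Psi(x).$$
The factor $\||W_0|\|\le\kappa^{k-m}$ is absorbed by (2.7).

*The first term.* Where $1-f(y_b)\ne0$ we have $|y_b-y_m|\le\ell(W_1)+1\le62$, and hence $|y_*-y_b|\le\ell(W_1)+29$. Insert the cutoffs $|y_b-y_m|\le62$ and $|y_*-y_b|\le\ell(W_1)+29$. The argument of $\Phi$ is now bounded, so we may replace $1-\Phi$ by a fixed compactly supported smooth function $s\mapsto\int\phi(\xi)e^{i\xi s}d\xi$. The term becomes
$$\int\phi(\xi)\;\Pi_D\Big(\Pi_{\ell(W_1)+29}\big(W_0W_1^{-\xi/L}\big)\cdot\big(\Pi_{62}(W'W_2)\big)^{\xi/L}\Big)\,d\xi .$$
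For $|\xi|\le L$, the first factor has negligible operator norm, by Corollary 2.4(b) and Lemma 1.1. For $|\xi|>L$, its norm is at most $\kappa^{2p}$, while $\int_{|\xi|>L}|\phi|$ is negligible. So the norm of this term is a negligible multiple of $\|\Pi_{62}(W'W_2)\|_2$.

*The last term.* Where $f(y_{b'})\ne0$ we have $|y_0-y_{b'}|\le\ell(W_2)+1$. Put $A=\Pi_{\ell(W_2)+1}(W_1W')$. In the same way, with another Schwartz function $\phi$, the term becomes
$$\int\phi(\xi)\;\Pi_D\big(W_0\,A^{-\xi/L}\,W_2^{\xi/L}\big)\,d\xi .$$
Corollary 2.4(c) applies for $|\xi|\le L$, because $D+2\le\ell(W_0)$. The range $|\xi|>L$ is treated as before. So the norm of this term is a negligible multiple of $\|\Pi_{62}(W_1W')\|_2$.

Both $W'W_2$ and $W_1W'$ have excess at least $x-180$ over the distance $62$. The induction hypothesis for them therefore loses at most $\tau^{-1/2}$ in comparison with (2.8). For large $\lambda$ the negligible factors are smaller than $\tau$. This completes Step 2.

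*Step 3: the case $D>28$.* Step 2 bounds $\|\Pi_{28}W\|_2$ by half of the right side of (2.8). On the support of $(\Pi_D-\Pi_{28})W$, the bisector function of the endpoints satisfies $f(y_0)-f(y_k)=1$. So we may apply (2.9) to $W$ with $b=0$ and $b'=k$. For every $u$,
$$\operatorname{ex}(W_u',D_0)+\operatorname{ex}(W_u'',D_0)\ge\ell(W)-1-4D_0+34=\operatorname{ex}(W,D).$$
Subadditivity gives $\Theta\ge\Psi(\operatorname{ex}(W,D))$, and the induction is complete. ⋄

### 2.5. The decay theorem

We now sum over words, choosing the factor $Y$ separately for each word.

**Theorem 2.6.** *There are $C$ and $\lambda_0$, depending only on $X,\Gamma,\omega,\delta$, with the following property. If $\lambda\ge\lambda_0$ and (2.1) holds, then for all $k\ge1$ and $D\ge18$,*
$$\big\|1_{d(x,x')\le DL}\,U^k(x,x')\big\|_2\le\lambda^{CD}e^{-k}.$$

**Proof.** Expand $U^k=(F+R)^k$. By Lemma 2.3 we may assume $\|F\|\le2$ and $\|R\|\le(4e)^{-p}$.

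Consider first the products in which $R$ occurs at least $k/p$ times. Estimate one factor $R$ in $\|\cdot\|_2$ and all other factors in operator norm. These products contribute at most
$$2^k\cdot2^k\,\kappa\,(4e)^{p-k}=C\kappa e^{-k}.$$

Expand the remaining products into words. There are at most $\lambda^{(r+1)k}$ words, and each has $w(W)\le2k/p=\alpha k/2r$. By (2.5), each has $\ell_j(W)\ge k/r$ for some $j$. Apply Proposition 2.5 to that factor, and use $\Psi(x)\ge\alpha x$. The total contribution is at most
$$\tau^{-2\alpha D}\big(\lambda^{r+1}\kappa^3\tau^{\alpha/2r}\big)^k .$$
Since $\kappa$ does not depend on $M$, we can fix $M$ so large that the bracket is at most $e^{-1}$. ⋄

## 3. Applications to the spectrum of projectively periodic operators

### 3.1. From decay to analyticity

**Lemma 3.1.** *Let $\lambda$ be large. Let $\varpi$ be a positive measure on $[0,\infty)$ such that*
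$$\varpi([0,\mu])\le B(1+\mu)^n\quad(\mu\ge0),\qquad\Big|\int h^k\,d\varpi\Big|\le Be^{-k}\quad(k\ge2).$$
*Then on $|\mu-\lambda|<L^{-6}$ the measure $\varpi$ has a density. This density extends holomorphically to the disc $\mathbb D=\{|z-\lambda|<L^{-6}\}$ and is bounded there by $B\lambda^C$.*

**Proof.** On the larger disc $|z-\lambda|\le1/L$ we have
$$h(z)=e^{-iT(z-\lambda)}(1+o(1)),\qquad ih'(z)=Te^{-iT(z-\lambda)}(1+o(1)).$$
So $\operatorname{Re}(ih')\ge cL$ there. It follows that
$$a(z,\mu)=\frac{h(\mu)^2\,(z-\mu)}{h(z)-h(\mu)}$$
is holomorphic and bounded when both variables lie in that disc, and that $|a(z,z)|\ge c/L$.

Let $I=[\lambda-1/L,\lambda+1/L]$. For $\mu\ge0$ outside $I$, (2.4) gives $|h(\mu)|\le1-cL^{-4}$. For $z\in\mathbb D$ we have $h(z)=1+O(L^{-5})$. Hence, on the upper half of $\mathbb D$,
$$\int\frac{h(\mu)^2}{h(z)-h(\mu)}\,d\varpi(\mu)=a(z,z)\int_I\frac{d\varpi(\mu)}{z-\mu}+\mathcal R(z),\tag{3.1}$$
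where
$$\mathcal R(z)=\int_I\frac{a(z,\mu)-a(z,z)}{z-\mu}\,d\varpi(\mu)+\int_{I^c}\frac{h(\mu)^2}{h(z)-h(\mu)}\,d\varpi(\mu)$$
is holomorphic on all of $\mathbb D$ and bounded by $B\lambda^C$.

Near $z=\lambda+\frac i2L^{-6}$ we have $|h(z)|\ge1+cL^{-5}>\sup_{\mathbb R}|h|$. There the left side of (3.1) equals
$$\sum_{k\ge0}h(z)^{-k-1}\int h^{k+2}\,d\varpi .$$
By hypothesis, this series converges on all of $\mathbb D$ and is $O(B)$. So $s(z)=\int_I(\mu-z)^{-1}d\varpi(\mu)$ continues from the upper half of $\mathbb D$ to $\mathbb D$, with bound $B\lambda^C$. By Stieltjes inversion, the required density is $\big(s(z)-\overline{s(\bar z)}\big)/2\pi i$, where $s$ now denotes the continuation. ⋄

### 3.2. The spectrum at high energy

We can now prove the main theorem.

**Theorem 3.2.** *Let $X$ be a product of rank one symmetric spaces of noncompact type, $\Gamma$ a cocompact lattice in $G$, and $\omega$ a $G$-invariant 2-form. For every $\varepsilon>0$ there is $C=C(X,\Gamma,\omega,\varepsilon)$ such that the following holds for every real $\Gamma$-invariant $V\in L^\infty(X)$, with $E_0=C(1+\|V\|_\infty)^{2+\varepsilon}$.*

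1. *The spectrum of $H$ contains $[E_0,\infty)$ and is purely absolutely continuous in $(E_0,\infty)$.*
2. *The function $N$ is real analytic on $(E_0,\infty)$. The spectral measure of every compactly supported $u\in L^2(X)$ has a real analytic density there.*
3. *For fixed $V$, as $E\to\infty$,*
$$N'(E)=\tfrac n2c_nE^{n/2-1}\big(1+O(E^{-1/2+\varepsilon})\big).$$

**Proof.** The reductions of §1.1 do not affect the statement. Choose $\delta$ small in terms of $\varepsilon$, and $C$ so large that Theorem 2.6 applies whenever $\lambda^2>E_0$.

Let $\varpi$ have distribution function $N(\mu^2)$. It satisfies the growth condition of Lemma 3.1 by (1.2). Since $U$ has propagation at most $L$, Theorem 2.6 gives, for $k\ge2$,
$$\operatorname{vol}(\mathcal F)\,\Big|\int h^kd\varpi\Big|=|\operatorname{tr}(U^{k-1}U)|\le\|1_{d\le18L}\,U^{k-1}\|_2\,\|U\|_2\le\lambda^Ce^{-k}.$$
By Lemma 3.1, $N(\mu^2)$ extends holomorphically to $\mathbb D$, with bound $\lambda^C$.

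If $u$ has compact support, take $DL$ larger than the diameter of the support. Theorem 2.6 then gives $|\langle U^ku,u\rangle|\le C_{u,\lambda}e^{-k}$, so Lemma 3.1 applies to the spectral measure of $u$ for $\sqrt H$. Since $\lambda>\sqrt{E_0}$ is arbitrary, (2) follows.

Compactly supported vectors are dense, so the spectrum in $(E_0,\infty)$ is purely absolutely continuous. The function $N$ is analytic on this half-line and unbounded by (1.2), so it is constant on no subinterval. Hence there is no gap, and (1) follows.

For (3), consider $N(z^2)-c_nz^n$. It is $O(\lambda^C)$ on $\mathbb D$, and by (1.2) it is $O(\lambda^{n-2})$ on the real diameter. Its Taylor polynomial at $\lambda$ of a suitable degree $O(\log\lambda)$ approximates it within $1$ on the disc of half the radius. Bernstein's inequality for this polynomial, at the midpoint of the real diameter, gives
$$2\lambda N'(\lambda^2)-nc_n\lambda^{n-1}=O(\lambda^{n-2}L^6\log\lambda).$$
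This is (3) when $3\delta<\varepsilon$. ⋄

### 3.3. The number of gaps

Let $\sigma$ be the multiplier of the projective action of $\Gamma$. The Kadison constant $C_\sigma(\Gamma)$ is the infimum of the traces of the nonzero projections in $C_r^*(\Gamma,\sigma)\otimes\mathbb K$, where $\mathbb K$ denotes the compact operators.

**Corollary 3.3 (The generalized Bethe–Sommerfeld conjecture).** *In the situation of Theorem 3.2, suppose that $\omega=0$, or that $C_\sigma(\Gamma)>0$. Then the spectrum of $H$ has finitely many gaps. For every $\varepsilon>0$, their number is at most $C(X,\Gamma,\omega,\varepsilon)(1+\|V\|_\infty)^{n+\varepsilon}$.*

**Proof.** If $\omega=0$, we may take $\Gamma$ torsion free. It satisfies the Baum–Connes conjecture by [La] and [Ch, Corollary 0.2]. Atiyah's $L^2$-index theorem [At] then shows that traces of projections are integers. So the Kadison constant is positive in both cases.

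The resolvent of $\Delta$ lies in $C_r^*(\Gamma,\sigma)\otimes\mathbb K$ [BS], and $V$ is a multiplier of this algebra. So the algebra contains the resolvent of $H$, and hence the projection $1_{(-\infty,E]}(H)$ for every $E$ in a gap. Projections belonging to distinct gaps differ by a nonzero projection. By Theorem 3.2, all gaps lie below $E_0$. Their number is therefore at most
$$1+\operatorname{vol}(\mathcal F)\,N(E_0)/C_\sigma(\Gamma),$$
and (1.2) gives the stated bound. ⋄

**Remarks 3.4.** Theorem 3.2 places no rationality condition on the flux. For these operators, Cantor spectrum of the kind sought in the generalized Ten Dry Martini Problem of [MM] can therefore occur only below $E_0$. We make no assertion about the spectral type in that range.

The proof does not cover irreducible factors of rank at least two, such as $SL_3(\mathbb R)/SO(3)$. The bisection in Proposition 2.5 needs an equivariant projection to a negatively curved space, so that Lemma 1.4 applies. We expect the result itself to persist.

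**Conjecture.** *Theorem 3.2 holds on every symmetric space of noncompact type.*

## References

[AK] V. Acosta and A. Klein, Analyticity of the density of states in the Anderson model on the Bethe lattice, *J. Statist. Phys.* 69 (1992).

[An] N. Anantharaman, Entropy and the localization of eigenfunctions, *Ann. of Math.* 168 (2008).

[At] M. F. Atiyah, Elliptic operators, discrete groups and von Neumann algebras, *Astérisque* 32–33 (1976).

[ABS] N. Avni, J. Breuer and B. Simon, Periodic Jacobi matrices on trees, *Adv. Math.* 370 (2020).

[BO] S. Becker and I. Oltman, Disorder on the hyperbolic square lattice I: Anderson delocalization and absolutely continuous spectrum, arXiv:2609.20798.

[BS] J. Brüning and T. Sunada, On the spectrum of gauge-periodic elliptic operators, *Astérisque* 210 (1992).

[CHMM] A. Carey, K. Hannabuss, V. Mathai and P. McCann, Quantum Hall effect on the hyperbolic plane, *Comm. Math. Phys.* 190 (1998).

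[Ch] I. Chatterji, Property (RD) for cocompact lattices in a finite product of rank one Lie groups with some rank two Lie groups, *Geom. Dedicata* 96 (2003); arXiv:math/0107001.

[CHH] M. Cowling, U. Haagerup and R. Howe, Almost $L^2$ matrix coefficients, *J. Reine Angew. Math.* 387 (1988).

[DT] B. Dahlberg and E. Trubowitz, A remark on two dimensional periodic potentials, *Comment. Math. Helv.* 57 (1982).

[FJ] M. Flensted-Jensen, Spherical functions on a simply connected semisimple Lie group II, *Math. Ann.* 228 (1977).

[HLMSU] K. Hippi, F. Lequen, S. Mikkelsen, T. Sahlsten and H. Ueberschär, Quantum mixing for Schrödinger eigenfunctions in Benjamini–Schramm limit, arXiv:2604.21582.

[KS] D. Kelmer and P. Sarnak, Strong spectral gaps for compact quotients of products of $PSL(2,\mathbb R)$, *J. Eur. Math. Soc.* 11 (2009); arXiv:0808.2368.

[Ko] T. Koornwinder, Jacobi functions and analysis on noncompact semisimple Lie groups, in *Special Functions: Group Theoretical Aspects and Applications*, Reidel, 1984.

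[La] V. Lafforgue, $K$-théorie bivariante pour les algèbres de Banach et conjecture de Baum–Connes, *Invent. Math.* 149 (2002).

[LS] E. Le Masson and T. Sahlsten, Quantum ergodicity and Benjamini–Schramm convergence of hyperbolic surfaces, *Duke Math. J.* 166 (2017).

[MM] M. Marcolli and V. Mathai, Twisted index theory on good orbifolds, I: noncommutative Bloch theory, *Commun. Contemp. Math.* 1 (1999).

[NS] B. Nica and J. Špakula, Strong hyperbolicity, *Groups Geom. Dyn.* 10 (2016); arXiv:1408.0250.

[P] L. Parnovski, Bethe–Sommerfeld conjecture, *Ann. Henri Poincaré* 9 (2008).

[Sh] N. Shimeno, The Plancherel formula for spherical functions with a one-dimensional $K$-type on a simply connected simple Lie group of Hermitian type, *J. Funct. Anal.* 121 (1994).

[Sk] M. M. Skriganov, The spectrum band structure of the three-dimensional Schrödinger operator with periodic potential, *Invent. Math.* 80 (1985).

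[Su] T. Sunada, Group $C^*$-algebras and the spectrum of a periodic Schrödinger operator on a manifold, *Canad. J. Math.* 44 (1992).
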